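\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf Blow-up of the critical norm for mass supercritical Schr\"odinger equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} {\small We study $H^1$ solutions of $i\psi_t+\Delta\psi+f(\psi)=0$ in $\R^N$, $N\ge1$, where $f$ behaves at infinity like a mass supercritical and Sobolev subcritical power $|\psi|^{p-1}\psi$. Let $L^{p_c}$ and $\dot H^{s_c}$ be the scale invariant spaces. We prove that every solution which blows up at a finite time $T$ satisfies
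\[
\|\psi(t)\|_{L^{p_c}}^{p_c}\ge c\,|\log(T-t)|\qquad\text{and}\qquad\|\psi(t)\|_{\dot H^{s_c}}^{2}\ge c\,|\log(T-t)|
\]
for all $t$ close to $T$. No symmetry, decay or blow-up rate is assumed, and both rates are attained by self-similar collapse. This removes the radial symmetry from a theorem of Merle and Rapha\"el and gives the optimal power of the logarithm. The result follows from an a priori bound of the gradient by the conserved quantities and the critical norm at a single time. We end with two open problems.}

\section{Introduction}

The subject of this paper is the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\psi_t+\Delta\psi+f(\psi)=0,\qquad\psi(0)=\psi_0\in H^1(\R^N,\mathbb C).
\end{equation}
Here $N\ge1$ and $f$ is an odd real function, extended to $\mathbb C$ by $f(z)=f(|z|)z/|z|$. With $F(s):=\int_0^sf$, the flow conserves the mass and the energy
\[
m:=\int_{\R^N}|\psi|^2dx,\qquad I:=\frac12\int_{\R^N}|\nabla\psi|^2dx-\int_{\R^N}F(|\psi|)\,dx .
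\]
When $f$ is mass subcritical, these two numbers bound the gradient. When $f$ is mass supercritical, the energy is unbounded from below on every sphere of $L^2$, and they do not. Jeanjean and Lu \cite{JL} developed the variational theory of standing waves with prescribed mass in this regime, and pointed to finite time blow-up as the expected form of instability of their ground states. For pure powers, blow-up and this instability go back to \cite{Gl,BC}. We address the question which then arises: is there a norm that takes over the role of the mass, so that no solution can blow up while it stays bounded?

For $f(z)=|z|^{p-1}z$ the scaling designates the candidates. Throughout the paper
\[
1+\frac4N<p<2^*-1,\qquad s_c:=\frac N2-\frac2{p-1}\in(0,1),\qquad p_c:=\frac{N(p-1)}2\in(2,p+1),
\]
where $2^*=2N/(N-2)$ if $N\ge3$ and $2^*=\infty$ otherwise. The transformation
\[
v_R(x):=R^{\frac2{p-1}}v(Rx),\qquad R>0,
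\]
preserves the norms of $\dot H^{s_c}$ and of the larger space $L^{p_c}$. The inequality $\|v\|_{p+1}^{p+1}\le C\|v\|_{p_c}^{p-1}\|\nabla v\|_2^2$ bounds the gradient by the energy only if $\|v\|_{p_c}$ is small. The local theory in $\dot H^{s_c}$ does not decide the matter either, because its existence time depends on the profile of the data and not only on their norm \cite{CW}.

Merle and Rapha\"el \cite{MR} answered the question for radial solutions in dimension $N\ge3$. They proved that blow-up at time $T$ forces $\|\psi(t)\|_{p_c}\ge|\log(T-t)|^\gamma$ for some $\gamma=\gamma(N,p)>0$. This is the analogue of the $L^3$ criterion for the Navier--Stokes equations \cite{ESS,Se}. Their proof uses a virial identity localized around the origin, as in \cite{OT}, and the radial symmetry controls the nonlinearity in the exterior region. The removal of the symmetry is discussed as an open problem in \cite{HR}. Cardoso and Farah \cite{CF} treated nonradial solutions when the nonlinearity carries a decaying factor $|x|^{-b}$, which provides the same exterior control. We know of no such result for general solutions of the translation invariant focusing equation.

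Very recently Yang \cite{Ya} introduced a virial multiplier adapted to the mass distribution of the solution. With it he proved finite time blow-up below the ground state, without symmetry or finite variance, for the cubic equation in $\R^3$. The range $0<s_c\le1/2$ is treated in \cite{X}. These works concern the occurrence of blow-up for a class of data, whereas we need an estimate valid for all solutions.

Our conditions on $f$ restrict only its regularity and its behavior at infinity.
\begin{itemize}
\item[$(A1)$] $f\in C^1(\R,\R)$ is odd and $|f'(s)|\le C(1+|s|^{p-1})$.
\item[$(A2)$] $\lim_{s\to+\infty}f(s)/s^p=1$.
\end{itemize}
Any other positive limit in $(A2)$ reduces to this one upon multiplying $\psi$ by a constant. Under $(A1)$, problem \eqref{NLS} has a unique maximal solution $\psi\in C([0,T),H^1)$, and $\|\nabla\psi(t)\|_2\to\infty$ as $t\to T$ if $T<\infty$; see \cite[Chapter 4]{Ca}. We write $I^+:=\max\{I,0\}$. Constants $C_f,c_f>0$ depend only on $N$ and $f$.

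Our first result says that, along the flow, a critical norm of any size controls the gradient.

\begin{theorem}\label{th:apriori}
Let $N\ge1$ and let $f$ satisfy $(A1)$ and $(A2)$. Every solution of \eqref{NLS} satisfies, for all $0<t<T$,
\begin{equation}\label{apriori}
\|\nabla\psi(t)\|_2^2\le C_f\big(1+m+I^++t^{s_c-1}\big)\exp\Big(C_f\min\big\{\|\psi(t)\|_{p_c}^{p_c},\ \|\psi(t)\|_{\dot H^{s_c}}^2\big\}\Big).
\end{equation}
If $f(z)=|z|^{p-1}z$, the term $1+m$ can be omitted.
\end{theorem}

The critical norm enters \eqref{apriori} only at the time $t$ itself. This is why the next theorem gives a full limit, and not merely a sequence of times.

\begin{theorem}\label{th:blowup}
Let $N\ge1$, let $f$ satisfy $(A1)$ and $(A2)$, and let $\psi$ be a maximal solution with $T<\infty$.
\begin{itemize}
\item[$(i)$] For all $t$ close to $T$,
\[
\|\psi(t)\|_{p_c}^{p_c}\ge c_f|\log(T-t)|\qquad\text{and}\qquad\|\psi(t)\|^2_{\dot H^{s_c}}\ge c_f|\log(T-t)| .
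\]
\item[$(ii)$] If $\psi(t_n)\to\psi^*$ in $L^2$ for some sequence $t_n\to T$, then $\psi^*\notin L^{p_c}$.
\item[$(iii)$] If $\psi$ blows up at the self-similar rate, that is $\|\nabla\psi(t)\|_2^2=O((T-t)^{s_c-1})$, then both quantities in $(i)$ are $O(|\log(T-t)|)$.
\end{itemize}
\end{theorem}

\begin{remark}
For the cubic equation in $\R^3$, Item $(i)$ reads $\int|\psi(t)|^3dx\ge c|\log(T-t)|$ with an absolute constant $c$. Solutions as in Item $(iii)$ were constructed in \cite{MRS} for $N\le5$ and $p$ close to $1+4/N$. Hence the powers of the logarithm in Item $(i)$ cannot be increased.
\end{remark}

Both theorems come from a regularity criterion at one time and one scale. We fix
\[
d:=2s_c,\qquad q:=\frac{p_c+p+1}2\in(p_c,p+1),\qquad\cN(v):=\int_{\R^N}\min\{|v|^2,|v|^q\}\,dx .
\]

\begin{theorem}\label{th:criterion}
Let $N\ge1$ and let $f$ satisfy $(A1)$ and $(A2)$. There is $\kappa=\kappa(N,f)\in(0,1)$ with the following property. If $\psi$ is an $H^1$ solution on $[t_0-R^2,t_0]$ and
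\[
R^{2-d}(1+m+I^+)\le\kappa,\qquad\cN\big(\psi(t_0)_R\big)\le\kappa,
\]
then $R^{2-d}\|\nabla\psi(t_0)\|_2^2\le1$.
\end{theorem}

We now describe the proof of Theorem \ref{th:criterion}. After rescaling and reversing time, we have a solution $u$ on $[0,1]$ whose energy is at most $\kappa$ and whose initial datum is small in $L^2+L^q$. Its total mass and its initial gradient may be arbitrarily large, and it may concentrate on a moving set of any shape. It is enough to find one time at which $\|\nabla u\|_2$ and $\|u\|_{p+1}$ are small.

For this we construct two functionals $\Phi$ and $\Xi$ of the density $|u|^2$. Let $\cE$ denote the sum of the kinetic energy and the size of the nonlinear term. Up to lower order terms,
\[
\Phi''\le-c\,\cE,\qquad|\Xi'|^2\le C\,\Xi\,\cE,\qquad|\Xi''|\le C\cE,\qquad|\Phi|\le\eta\,\Xi,
\]
where $\eta$ is as small as we wish. Thus $\Phi$ controls a time integral of $\cE$, this integral controls the growth of $\Xi$, and the factor $\eta$ closes the loop. Neither the total mass nor the initial gradient enters.

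The functional $\Phi$ replaces the variance. Its first variation is a weight whose Hessian is almost bounded by the identity, and is close to the identity in enough directions at every point $x$ where some ball $B(x,s)$ carries a mass of order $s^d$ or more. When $d=1$ we obtain it by localizing and truncating the projection and logarithmic averaging of \cite{Ya,X}. When $d>1$, one-dimensional marginals no longer detect these points. For all $d\ne1$ we build the weight scale by scale out of convex functions of one or two variables.

The paper is organized as follows. Section \ref{s:prelim} collects preliminary results and states the key Lemma \ref{l:key}. That lemma is proved in Section \ref{s:one} for $d=1$ and in Section \ref{s:multi} for $d\ne1$. Section \ref{s:proofs} contains the proofs of the theorems, and Section \ref{s:final} some consequences and open problems.

\section{Preliminary results}\label{s:prelim}

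Constants $C,c>0$ depend only on $N$ and $p$, and any further dependence is shown by subscripts. We let
\[
k:=1\ \text{ if }d\le1,\qquad k:=2\ \text{ if }d>1 .
\]
Since $d=N-4/(p-1)$ and $0<d<2$, we have $k-1<d\le k\le N$ and $d<N$.

If $\psi$ solves \eqref{NLS}, then $\psi(t_0+R^2t)_R$ and $\overline{\psi(t_0-R^2t)}_R$ solve
\begin{equation}\label{NLSR}
iu_t+\Delta u+f_R(u)=0,\qquad f_R(z):=R^{\frac{2p}{p-1}}f\big(R^{-\frac2{p-1}}z\big).
\end{equation}
The mass is multiplied by $R^{-d}$. The energy, $\|\nabla\psi\|_2^2$ and $\|\psi\|_{p+1}^{p+1}$ are multiplied by $R^{2-d}$. Let $F_R(s):=\int_0^sf_R$ and $\widetilde F_R(s):=f_R(s)s-2F_R(s)$. By $(A1)$ and $(A2)$, we have $|Df_R(z)|\le C_f(R^2+|z|^{p-1})$ and, for all $\eta>0$ and $s\ge0$,
\begin{equation}\label{approx}
\Big|F_R(s)-\frac{s^{p+1}}{p+1}\Big|+\Big|\widetilde F_R(s)-\frac{p-1}{p+1}s^{p+1}\Big|\le\eta s^{p+1}+C_{f,\eta}R^2s^2 .
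\end{equation}

Until the end of Section \ref{s:multi}, $u\in C(\cI,H^1)$ is a nonzero solution of \eqref{NLSR} on a compact interval $\cI$. We set
\[
\rho:=|u|^2,\qquad j:=\operatorname{Im}(\bar u\nabla u),\qquad\mathsf p:=\widetilde F_R(|u|),\qquad\mathsf e:=|\nabla u|^2+|\mathsf p|,
\]
\[
K(t):=\int|\nabla u|^2dx,\qquad Z(t):=\int|u|^{p+1}dx,\qquad\cE(t):=\int\mathsf e\,dx .
\]
Let $\bar q>2$ be given by $2/\bar q=N/2-N/(p+1)$, so that $(\bar q,p+1)$ is a Strichartz pair. Then $\nabla u\in L^{\bar q}(\cI,L^{p+1})$, see \cite[Chapter 4]{Ca}. For a smooth real $g(x)$ which is bounded together with its derivatives, we have the classical virial identities
\begin{equation}\label{virial}
\frac{d}{dt}\int g\rho=2\int\nabla g\cdot j,\qquad\frac{d^2}{dt^2}\int g\rho=\cV[g],
\end{equation}
where
\[
\cV[g]:=4\int D^2g(\nabla u,\nabla\bar u)-2\int\Delta g\,\mathsf p+\int\nabla\Delta g\cdot\nabla\rho .
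\]
They are justified by mollifying the equation in $x$. Their right-hand sides are continuous in $t$. Note that $|j|\le|u||\nabla u|$ and $|\nabla\rho|\le2|u||\nabla u|$.

\begin{lemma}\label{l:local}
There is $\kappa_1=\kappa_1(N,f)>0$ such that the following holds. If $|\cI|\le1$, $R^2(1+\|u\|_2^2)\le\kappa_1$, and $K(s)+Z(s)\le\kappa_1$ for some $s\in\cI$, then $K\le1$ on $\cI$.
\end{lemma}

\begin{proof}
By \eqref{approx} and the conservation of energy, $Z\le C_f(K+\kappa_1)$ on $\cI$. On a subinterval containing $s$, let $\|\cdot\|$ be the norm of $L^\infty L^2\cap L^{\bar q}L^{p+1}$. The Strichartz and H\"older inequalities give
\[
\|\nabla u\|\le C\sqrt{\kappa_1}+C_f\big(R^2+\sup Z^{\frac{p-1}{p+1}}\big)\|\nabla u\| .
\]
If $\kappa_1$ is small, the bound $K\le\sqrt{\kappa_1}$ on the subinterval therefore improves to $K\le C\kappa_1$. We conclude by continuity.
\end{proof}

Let $\omega(y):=\exp(-\sqrt{1+|y|^2})$. This function is radially decreasing and satisfies $|\nabla\log\omega|\le1$, $e^{-1-|y|}\le\omega(y)\le e^{-|y|}$, $|D^2\omega|+|D^3\omega|\le C\omega$, and $\omega\ge1/5$ on the unit ball. We measure the mass at unit scale by
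\[
M:=\omega*\rho>0,\qquad X(t):=\int M^{q/2}dx .
\]

\begin{lemma}\label{l:X}
\begin{itemize}
\item[$(i)$] $\sup M\le CX^{2/q}$ and $X\le C\big(\cN(u)+\cN(u)^{q/2}\big)$.
\item[$(ii)$] If $M\le1$ on $\cI\times\R^N$, then $X\in W^{2,\infty}(\cI)$, $|X'|^2\le CX\cE$ and $|X''|\le C\cE+X$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ The first bound follows from $|\nabla\log M|\le1$. For the second, Young's inequality gives $\|M\|_{q/2}\le C\|\rho\one_{\rho\le1}\|_{q/2}+C\|\rho\one_{\rho>1}\|_1$.

$(ii)$ Let $E:=\omega*\mathsf e$. By \eqref{virial}, $|\partial_tM|\le C\sqrt{ME}$ and $|\partial_t^2M|\le C(E+\sqrt{ME})$. Since $M\le1$ and $q>2$, we get $|\partial_tM^{q/2}|\le CM^{q/4}E^{1/2}$ and $|\partial_t^2M^{q/2}|\le C(E+M^{q/4}E^{1/2})$. It remains to integrate in $x$.
\end{proof}

Given $\eta,s_0\in(0,1)$, we put $\theta:=\eta^{2/(p-1)}$ and define the set of dense points
\[
\cD(t):=\Big\{x\in\R^N~\Big|~\int_{B(x,s)}\rho(t)\ge\theta s^d\ \text{ for some }s\in(s_0,1]\Big\}.
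\]
Outside this set the nonlinearity is negligible. The proof uses the pointwise method of Hedberg \cite{He}.

\begin{lemma}\label{l:dilute}
If $s_0$ is small enough, depending on $\eta$ and $u$, then for all $t\in\cI$
\[
\int_{\R^N\setminus\cD(t)}|u|^{p+1}dx\le C\eta(K+Z)+C\int M^{\frac{p+1}2}dx .
\]
\end{lemma}

\begin{proof}
Let $g$ be the Hardy--Littlewood maximal function of $|\nabla u|$, so that $\int g^2\le CK$. By the Poincar\'e inequality, for almost every $x$ and all $s>0$,
\begin{equation}\label{hedberg}
|u(x)|\le C_1s\,g(x)+C_1\Big(s^{-N}\int_{B(x,s)}\rho\Big)^{1/2}.
\end{equation}
Take such an $x\notin\cD(t)$ with $u(x)\neq0$, and define $s$ by $|u(x)|=2C_1\theta^{1/2}s^{-2/(p-1)}$. Then $s^2|u(x)|^{p-1}=C\eta$.

If $s_0<s\le1$, then \eqref{hedberg} gives $|u|\le2C_1sg$ at $x$, and so $|u|^{p+1}\le C\eta g^2$. If $s>1$, then $|u|^{p-1}\le C\eta$ at $x$, and \eqref{hedberg} with radius $1$ gives $|u|\le C\max\{g,M^{1/2}\}$. Hence $|u|^{p+1}\le C\eta g^2+CM^{(p+1)/2}$.

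The remaining points satisfy $|u|\ge c\theta^{1/2}s_0^{-2/(p-1)}$. Since $u(\cI)$ is compact in $L^{p+1}\setminus\{0\}$, they contribute at most $\eta Z$ when $s_0$ is small.
\end{proof}

The next lemma is the core of the paper.

\begin{lemma}\label{l:key}
For every small $\eta>0$ there are $\beta,C_\eta>0$, depending only on $N,p,\eta$, with the following property. Assume that $X\le\beta$ on $\cI$ and let $s_0\in(0,1)$. Then there exist $\Phi,Y\in W^{2,\infty}(\cI)$ and a function $h(t,x)$ such that
\begin{itemize}
\item[$(i)$] $0\le Y\le C_\eta\,\cN(u)$ and $|\Phi|\le C\eta(X+Y)$ on $\cI$;
\item[$(ii)$] $|Y'|^2\le CY\cE$ and $|Y''|\le C\cE$;
\item[$(iii)$] $-C\eta\le h\le C$ everywhere, and $h(t,x)\ge N-k+1-C\eta$ for $x\in\cD(t)$;
\item[$(iv)$] $\Phi''\le4K-2\int h\,\mathsf p\,dx+C\eta\,\cE$ almost everywhere on $\cI$.
\end{itemize}
\end{lemma}

It is essential that $C$ does not depend on $\eta$. By Lemma \ref{l:X} $(i)$, the choice of $\beta$ makes $\sup M$ smaller than any prescribed function of $\eta$. This is the only way in which $\beta$ is used.

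\section{The case $d=1$}\label{s:one}

Here $k=1$, $N\ge2$ and $p=1+4/(N-1)\le5$, so that $q<6$. We shall take $Y=0$.

\subsection{An obstacle problem on the line}

Let $\nu\in H^1(\R)$ be nonnegative with compact support, and let $V''=\nu$. For $\lambda>0$, let $v_\lambda\ge0$ be the difference between the function $\lambda s^2/2-V(s)$ and its convex envelope. Then $v_\lambda\in C^{1,1}$, and $v_\lambda$ is nonincreasing in $\lambda$.

By a tent at $s$ we mean a continuous function of integral one which, for some $s_-<s<s_+$, is affine on $[s_-,s]$ and on $[s,s_+]$ and vanishes elsewhere. Let $\Theta(s)\ge\nu(s)$ be the supremum of the integrals of $\nu$ against the tents at $s$.

A function exceeds its convex envelope at $s$ exactly when its second divided difference at some $s_-<s<s_+$ is negative. This divided difference is half the integral of the second derivative against the tent. The envelope is affine on each interval where it differs from the function. Therefore
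\begin{equation}\label{obst}
\{v_\lambda>0\}=\{\Theta>\lambda\},\qquad v_\lambda''=(\lambda-\nu)\one_{\{\Theta>\lambda\}}\quad\text{a.e.}
\end{equation}
The components of $\{v_\lambda>0\}$ are bounded and $v_\lambda'$ vanishes at their ends, so $\nu$ has mean $\lambda$ on each of them. Consequently
\begin{equation}\label{size}
|\{\Theta>\lambda\}|\le\|\nu\|_1/\lambda,\qquad|v_\lambda'|\le\|\nu\|_1 .
\end{equation}
By \eqref{obst}, $\int v_\lambda'w'\ge\int(\nu-\lambda)w$ for all compactly supported $w\ge0$ in $H^1$, with equality for $w=v_\lambda$. If tildes refer to a second density $\tilde\nu$, it follows that
\begin{equation}\label{dual}
D_\lambda:=\frac12\int v_\lambda'^2=\max_{w\ge0}\int\Big((\nu-\lambda)w-\frac12w'^2\Big),\qquad\int(v_\lambda'-\tilde v_\lambda')^2\le\int(\nu-\tilde\nu)(v_\lambda-\tilde v_\lambda).
\end{equation}

Set $\lambda_0:=\eta\theta/8$ and $\lambda_1:=\eta e^{-1/\eta}\lambda_0$. We average with respect to the probability measure $\eta\,d\lambda/\lambda$ on $[e^{-1/\eta}\lambda_0,\lambda_0]$:
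\[
A:=\eta\int_{e^{-1/\eta}\lambda_0}^{\lambda_0}\frac{v_\lambda-v_{\eta\lambda}}{\lambda}\,\frac{d\lambda}\lambda,\qquad\varphi:=\eta\int_{e^{-1/\eta}\lambda_0}^{\lambda_0}\frac{D_\lambda-D_{\eta\lambda}}{\lambda}\,\frac{d\lambda}\lambda .
\]

\begin{lemma}\label{l:line}
\begin{itemize}
\item[$(i)$] $-\eta\le A''\le1-\eta$, and $A''=1-\eta$ on $\{\Theta>\lambda_0\}$.
\item[$(ii)$] $|\varphi|\le C_\eta\|\nu\|_1^3$. If $\nu\le\lambda_1$, then $A=0$ and $\varphi=0$. If $\|\nu\|_1\le\eta\lambda_1$, then $|A|,|A'|\le\eta$.
\item[$(iii)$] $\|A'''\|_2\le C_\eta\|\nu'\|_2$ and $\int\nu|A'''|^2\le C\eta^2\int_{\{\nu>0\}}\nu'^2/\nu$.
\item[$(iv)$] $\int(A-\tilde A)(\nu-\tilde\nu)\le0$ for any two densities.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a:=(v_\lambda-v_{\eta\lambda})/\lambda\le0$. By \eqref{obst}, $a''$ equals $1-\eta$ on $\{\Theta>\lambda\}$ and $\nu/\lambda-\eta$ on $\{\eta\lambda<\Theta\le\lambda\}$. Elsewhere $a$, $a'$ and $a''$ vanish. Together with \eqref{size}, this gives $(i)$ and $(ii)$.

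$(iii)$ We argue as in \cite{Ki}. The function $\Theta$ is the supremum of countably many convolutions $\tau_i*\nu$, where each $\tau_i$ is a tent at $0$. The function $\sup_i\tau_i*|\nu'|$ has $L^2$ norm at most $C\|\nu'\|_2$ by the maximal theorem. Passing to the limit in finite maxima, we see that $\Theta$ is locally absolutely continuous and $|\Theta'|\le\sup_i\tau_i*|\nu'|$. A tent at $s$ is a superposition of indicator functions of intervals containing $s$. Hence
\[
|\Theta'(s)|\le\Theta(s)\mathcal M(s),\qquad\mathcal M(s):=\sup_{s_-<s<s_+}\ \int_{s_-}^{s_+}|\nu'|\Big/\int_{s_-}^{s_+}\nu .
\]
On the line, the uncentered maximal operator of any measure is bounded on $L^2$ of that measure, with an absolute constant. Thus $\int\nu\mathcal M^2\le C\int_{\{\nu>0\}}\nu'^2/\nu$.

By \eqref{obst}, $A''=\mathcal B(\Theta,\nu)$, where
\[
\mathcal B(\Theta,\nu):=\eta\int_{e^{-1/\eta}\lambda_0}^{\lambda_0}\Big[\Big(1-\frac\nu\lambda\Big)\one_{\lambda<\Theta}-\Big(\eta-\frac\nu\lambda\Big)\one_{\eta\lambda<\Theta}\Big]\frac{d\lambda}\lambda .
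\]
On $\{0\le\nu\le\Theta\}$ this function is Lipschitz, vanishes for $\Theta\le\lambda_1$, and satisfies $|\partial_\Theta\mathcal B|\le2\eta/\Theta$ and $|\partial_\nu\mathcal B|\le\eta/\Theta$. So $|A'''|\le2\eta(|\Theta'|+|\nu'|)\Theta^{-1}\one_{\{\Theta>\lambda_1\}}$, and both bounds follow.

$(iv)$ Let $\varrho:=\eta\lambda-\nu-v_{\eta\lambda}''=(\eta\lambda-\nu)\one_{\{\Theta\le\eta\lambda\}}$. Then $\nu=\eta\lambda-\varrho+\lambda a''-v_\lambda''$. Writing $[w]:=w-\tilde w$ and integrating by parts,
\[
\int[a][\nu]=-\lambda\int[a']^2+\int[-a]\,[\varrho]+\int[1-\eta-a'']\,[v_\lambda].
\]
Each of the pairs $(-a,\varrho)$ and $(1-\eta-a'',v_\lambda)$ consists of nonnegative functions with zero product. So the last two integrands are nonpositive. We conclude by averaging in $\lambda$.
\end{proof}

\subsection{Proof of Lemma \ref{l:key} when $d=1$}

Fix a real $\chi\in C_0^\infty(B(0,1))$ with $\int\chi^2=1$, and let $\chi_z:=\chi(\cdot-z)$. For $z\in\R^N$ and $1\le i\le N$, let $\nu_{z,i}(t,s)$ be the integral of $\chi_z^2\rho(t)$ over the hyperplane $\{x_i=s\}$. Let $A_{z,i}$ and $\varphi_{z,i}$ be the associated objects, and define
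\[
g_{z,i}(t,x):=\chi_z^2(x)A_{z,i}(t,x_i),\qquad\Phi:=\sum_{i}\int\varphi_{z,i}\,dz,\qquad h:=\sum_i\int\Delta g_{z,i}\,dz .
\]
Denote by $m_z\le5M(z)$ and $K_z$ the integrals of $\rho$ and $|\nabla u|^2$ over $B(z,1)$. We omit the indices $z,i$ from $\nu,A,\varphi,g$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{marg}
\|\nu\|_1\le Cm_z,\qquad\sup\nu\le\|\nu'\|_1\le C\big(m_z+\sqrt{m_zK_z}\big),\qquad\int_{\{\nu>0\}}\frac{\nu'^2}\nu\le C(m_z+K_z).
\end{equation}
In particular, by Lemma \ref{l:line} $(ii)$, only a bounded set of points $z$ contributes, uniformly in $t$. We take $\beta$ so small that $\|\nu\|_1\le\eta\lambda_1$. Since $q<6$, we may also assume that $|\Phi|\le C_\eta\int M^3\le\eta X$. This proves Items $(i)$ and $(ii)$ of Lemma \ref{l:key}.

By Lemma \ref{l:line} $(ii)$,
\begin{equation}\label{hessg}
D^2g=\chi_z^2A''\,e_i\otimes e_i+O(\eta)\one_{B(z,1)},\qquad|\nabla\Delta g|\le\chi_z^2|A'''|+C\one_{B(z,1)} .
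\end{equation}
Thus $-C\eta\le h\le C$. Let $x\in\cD(t)$, with radius $s$. Then $s\le5M(x)/\theta$ is small. Hence, if $\chi_z^2(x)\ge2\eta$, then $\chi_z^2\ge\eta$ on $B(x,s)$. The tent at $x_i$ with base $[x_i-2s,x_i+2s]$ then gives $\Theta(x_i)\ge\eta\theta/4>\lambda_0$, so that $A''(x_i)=1-\eta$. The other points $z$ contribute at most $C\eta$ to $\int\chi_z^2(x)\,dz=1$. Therefore $h(t,x)\ge N-C\eta$, which proves Item $(iii)$.

We next show that $\varphi''\le\cV[g(t)]$ for almost every $t$. Since $H^1(\R^N)$ embeds into $L^\infty_{x_i}(L^2(\R^{N-1}))$, the marginals of $|j|$ and $|\nabla\rho|$ lie in $C(\cI,L^2(\R))$. Hence $t\mapsto\nu(t)$ is continuous in $H^1(\R)$ and of class $C^1$ in $H^{-1}(\R)$. For the same reason, mollification and Lemma \ref{l:line} $(iii)$ extend \eqref{virial} to the weight $g(t)$, for each fixed $t$.

For $\lambda\ge\lambda_1$, the functions $v_\lambda$ are supported in $[z_i-2,z_i+2]$. So \eqref{dual} shows that $t\mapsto A(t)$ is Lipschitz in $H^1$, and that $\varphi$ is $C^1$ with $\varphi'=\langle A,\partial_t\nu\rangle$. For $\tau>0$ we obtain
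\[
\varphi'(t+\tau)-\varphi'(t)=\int_t^{t+\tau}\cV[g(t)](t')\,dt'+\big\langle A(t+\tau)-A(t),\partial_t\nu(t+\tau)\big\rangle .
\]
Both terms are $O(\tau)$, uniformly in $t$ and $z$. Hence $\varphi$ and $\Phi$ belong to $W^{2,\infty}(\cI)$. The last term equals $\tau^{-1}\langle A(t+\tau)-A(t),\nu(t+\tau)-\nu(t)\rangle+o(\tau)$, which is at most $o(\tau)$ by Lemma \ref{l:line} $(iv)$. So $\varphi''\le\cV[g]$.

Finally, if $A\not\equiv0$, then $\sup\nu>\lambda_1$. As $m_z$ is small, \eqref{marg} then forces $m_z\le\eta^2K_z$. By \eqref{hessg}, \eqref{marg} and Lemma \ref{l:line} $(iii)$, in all cases
\[
\Big|\int\nabla\Delta g\cdot\nabla\rho\Big|\le2\Big(\int\nu|A'''|^2\Big)^{1/2}\Big(\int\chi_z^2|\nabla u|^2\Big)^{1/2}+C\eta K_z\le C\eta K_z .
\]
It follows that $\varphi''\le4\int\chi_z^2|\partial_iu|^2-2\int\Delta g\,\mathsf p+C\eta K_z$. Summing over $i$ and integrating in $z$, we get Item $(iv)$.\hfill$\square$

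\section{The case $d\ne1$}\label{s:multi}

In this section $d<k$.

\subsection{Convex functions adapted to a measure}

We need to select a convex function on $\R^k$ whose Laplacian is large at every place where a given measure is concentrated. The selection must be the first variation of a concave functional. We use a regularized form of the dual problem of optimal transport to the unit ball. The gain $\mu^{1/k}/r$ below is related to the covering of planar sets by Lipschitz strips in \cite{ACP}. In this subsection $B_s$ is the closed ball of radius $s$ centered at $0\in\R^k$.

\begin{lemma}\label{l:convex}
Let $0<r\le1/5$ and $0<\mu\le1$. There exist
\begin{itemize}
\item smooth convex functions $U_1,\dots,U_J$ on $\R^k$ with $|\nabla U_i|\le1$, and $0\le U_i\le9$ on $B_2$,
\item a smooth concave function $\cG$ on $\R^J$ with $\min_i\xi_i\le\cG(\xi)\le\max_i\xi_i$, whose partial derivatives $\pi_i:=\partial_i\cG$ are positive and have sum one,
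\end{itemize}
with the following property. If $\nu$ is a positive measure on $B_2$ of mass at most one and $\xi_i=\int U_i\,d\nu$, then
\[
\sum_i\pi_i(\xi)\,\Delta U_i(y)\ge c\,\frac{\mu^{1/k}}r\qquad\text{whenever }\ \nu(y+B_r)\ge\mu .
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth even probability density supported in $B_{5r}$, with $\phi\ge cr^{-k}$ on $B_{4r}$. For a bounded measurable function $V$ on $B_1$ with mean zero, set
\[
U_V(x):=\sup_{\zeta\in B_1}\big(\zeta\cdot x-V(\zeta)\big),\qquad\mathcal J(V):=\int U_V\,d(\phi*\nu).
\]
The function $U_V$ is convex and $1$-Lipschitz. Averaging in $\zeta$ shows that it is nonnegative. Assume that $\nu(y+B_r)\ge\mu$, so that $(\phi*\nu)(y+B_r)\ge c_1\mu$. Define $\gamma,\varsigma>0$ by $(3\gamma/r)^k=c_1\mu/2$ and $3\varsigma=\gamma c_1\mu/2$.

\smallskip
\textbf{Claim.} \emph{If $\mathcal J(V)\le\inf\mathcal J+2\varsigma$, then $\Delta(\phi*U_V)(y)\ge c\mu^{1/k}/r$.}

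We combine the second order Poincar\'e inequality with the bound of a convex function by its $L^1$ mean on a larger ball \cite[Section 6.3]{EG}. This gives an affine function $P$, with gradient $\zeta_0$, such that
\[
\sup_{y+B_{2r}}|U_V-P|\le Cr^{2-k}(\Delta U_V)(y+B_{4r})\le Cr^2\Delta(\phi*U_V)(y).
\]
It suffices to show that the left-hand side exceeds $\gamma$. Suppose that it does not, and let $G:=\{\zeta\in B_1:|\zeta-\zeta_0|<3\gamma/r\}$. For $x\in y+B_r$ and $\zeta\in B_1\setminus G$, put $x':=x+r(\zeta-\zeta_0)/|\zeta-\zeta_0|$. Then
\[
\zeta\cdot x-V(\zeta)\le U_V(x')-\zeta\cdot(x'-x)\le U_V(x)+2\gamma-r|\zeta-\zeta_0|\le U_V(x)-\gamma .
\]
Let $g:=|G|/|B_1|\le c_1\mu/2$ and $V_*:=V+\gamma(\one_G-g)$. We have $U_{V_*}\le U_V+\gamma g$ everywhere, and $U_{V_*}\le U_V+\gamma g-\gamma$ on $y+B_r$. Hence $\mathcal J(V_*)\le\mathcal J(V)-3\varsigma$. This contradiction proves the Claim.
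\smallskip

The measure $\phi*\nu$ is supported in $B_3$. If $U_V(0)>6$, then $U_V(x)\ge3\ge|x|$ on $B_3$, so $\mathcal J(V)\ge\mathcal J(0)$. The infimum can thus be taken over those $V$ with $U_V(0)\le6$. The corresponding functions $U_V$ form a precompact subset of $C(B_3)$. Choose a finite $\varsigma$-net $U_{V_1},\dots,U_{V_J}$ in it, independently of $\nu$, and let $U_i:=\phi*U_{V_i}$. Then $\xi_i=\mathcal J(V_i)$, and the Claim applies to every $i$ with $\xi_i\le\min_l\xi_l+\varsigma$.

Finally take $\cG(\xi):=-\tau\log\big(J^{-1}\sum_ie^{-\xi_i/\tau}\big)$ with $Je^{-\varsigma/\tau}\le1/2$. The other indices have total weight $\sum\pi_i\le1/2$, and they satisfy $\Delta U_i\ge0$.
\end{proof}

\subsection{Construction of the functionals}

Fix $d<d_1<d_2<k$ and an integer $n_1\ge1$ with $(n_1+1)d_1<n_1d_2$, depending only on $N$ and $p$. Given $\eta$, we shall choose $\delta$ small, then $\eps$ small, and finally $\beta$ small. Constants $C_\delta$ may depend on $N,p,\eta,\delta$, but not on $\eps$, $s_0$ or $u$.

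Let $\ell_n:=\delta^n$ and $\omega_n:=\omega(\cdot/\ell_n)$, and fix $\bar n$ with $\ell_{\bar n}\le s_0$. We define the following functions of $(t,x)$, the first two for $n\ge-n_1$ and the others for $n\ge0$:
\[
M_n:=\omega_n*\rho,\qquad W_n:=\Big(\frac{M_n}{\ell_n^d}\Big)^\eps,\qquad S_n:=\sum_{0\le l<n}W_l,\qquad b_n:=\frac{W_n}{(1+S_n)(1+S_{n+1})} .
\]
We have $M_{n+1}\le M_n$ and $|\nabla\log M_n|\le1/\ell_n$. Since $M_n\le C\ell_n^N\sup M$ for $n\le0$, we can choose $\beta$ so that
\begin{equation}\label{top}
W_n\le\eps^2\qquad\text{for }-n_1\le n\le0 .
\end{equation}
From $W_{n+1}\le\delta^{-d\eps}W_n$ we get $W_n\le W_0+(\delta^{-d\eps}-1)S_n\le C_\delta\eps(1+S_n)$. Also $b_n=(1+S_n)^{-1}-(1+S_{n+1})^{-1}$. Therefore
\begin{equation}\label{bn}
\sum_{n\ge0}b_n\le1,\qquad b_n\le C_\delta\eps,\qquad b_{n+1}\le2b_n,\qquad|\nabla\log b_n|\le\frac{3\eps}{\ell_n}\le\frac1{2\ell_n}.
\end{equation}

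The number $b_n$ will be the amplitude used at the scale $\ell_n$. We switch this scale off where the density is too flat or too small. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\theta_n:=(\eps/(n+1))^{2/\eps}$ and
\[
\sigma_n:=\vartheta^2\Big(\log\frac{M_n}{\delta^{n_1d_2}M_{n-n_1}}\Big)\,\vartheta^2\Big(\log\frac{M_n}{\theta_n\ell_n^d}\Big).
\]
This function and its time derivatives vanish outside the set
\[
\Omega_n:=\big\{z~\big|~M_n(z)\ge\delta^{n_1d_2}M_{n-n_1}(z),\ \ M_n(z)\ge\theta_n\ell_n^d\big\},
\]
which is bounded uniformly in $t\in\cI$.

Apply Lemma \ref{l:convex} with $r:=\delta^{d_2/k}$ and $\mu:=\delta^{d_1}/20$. Fix $\chi\in C_0^\infty(B(0,1))$ with $0\le\chi\le1/5$ and $\chi=1/5$ on $B(0,1/2)$; thus $\chi\le\omega$. Let $\Pi$ run over the coordinate projections $\R^N\to\R^k$. For a symmetric matrix $L$ with $0\le L\le2\,\Id$, set
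\[
\alpha_{\Pi,i}(y;L):=\chi(y)\,U_i(\Pi Ly).
\]
This function and its first derivatives in $(y,L)$ are bounded by $C$. Its derivatives of order at most four are bounded by $C_\delta$. Moreover
\begin{equation}\label{hessalpha}
\big|D_y^2\alpha_{\Pi,i}-\chi(y)\,L\Pi^TD^2U_i(\Pi Ly)\Pi L\big|\le C .
\end{equation}

We now define matrices $L_n(t,x)$ and weights $a_n(t,x)$ by induction. The matrix $L_n$ records how much room is left between the Hessian built so far and the identity. Let $L_0:=\Id$ and, given $L_n$,
\begin{align*}
\xi_{n,\Pi,i}(z)&:=\frac1{M_n(z)}\int\alpha_{\Pi,i}\Big(\frac{x-z}{\ell_n};L_n(z)\Big)\rho(x)\,dx,\\
a_n(x)&:=\eta\,\ell_n^{2-N}\int b_n(z)\sigma_n(z)\sum_{\Pi,i}\pi_i\big(\xi_{n,\Pi}(z)\big)\,\alpha_{\Pi,i}\Big(\frac{x-z}{\ell_n};L_n(z)\Big)dz,\\
L_{n+1}&:=L_n-D^2a_n+C_0\eta\,b_n\Id .
\end{align*}
Here $\xi_{n,\Pi}=(\xi_{n,\Pi,i})_i\in[0,9]^J$, and $C_0=C_0(N)$ is fixed in the next lemma. Finally, with sums over $0\le n<\bar n$,
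\[
Y:=\sum_n\ell_n^{2-N}\int b_n\sigma_nM_n\,dz,\qquad\Phi:=\eta\sum_{n,\Pi}\ell_n^{2-N}\int b_n\sigma_nM_n\,\cG(\xi_{n,\Pi})\,dz,
\]
\[
a:=\sum_na_n,\qquad h:=\Delta a .
\]

\subsection{The Hessian of the weight}

In this subsection $t$ is fixed.

\begin{lemma}\label{l:matrix}
For a suitable $C_0$, one has $0\le L_n\le(1+2C_0\eta)\Id\le2\,\Id$ for all $n$, and
\begin{equation}\label{riccati}
0\le L_{n+1}-L_n+L_nH_nL_n\le2C_0\eta\,b_n\Id,
\end{equation}
where
\[
H_n(x):=\frac{\eta}{\ell_n^{N}}\int b_n(z)\sigma_n(z)\chi\Big(\frac{x-z}{\ell_n}\Big)\sum_{\Pi,i}\pi_i(\xi_{n,\Pi}(z))\,\Pi^TD^2U_i\Big(\Pi L_n(z)\frac{x-z}{\ell_n}\Big)\Pi\,dz\ \ge0 .
\]
In particular, $-C\eta\,\Id\le D^2a\le(1+C\eta)\Id$ and $h\ge N-\tr L_{\bar n}$.
\end{lemma}

\begin{proof}
Assume that $0\le L_l\le2\,\Id$ for $l\le n$. By \eqref{bn}, $|\nabla(L_{l+1}-L_l)|\le C_\delta\eps/\ell_l$, and so $|\nabla L_n|\le C_\delta\eps/\ell_n$. In $D^2a_n(x)$ only the points $z\in B(x,\ell_n)$ occur, and there $b_n(z)\le2b_n(x)$. We use \eqref{hessalpha} and replace the two outer factors $L_n(z)$ by $L_n(x)$, at a further cost $C_\delta\eps\le1$. This gives
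\[
|D^2a_n-L_nH_nL_n|\le C_0\eta\,b_n
\]
in operator norm, with $C_0$ depending only on $N$. Hence \eqref{riccati} holds.

Since $0\le H_n\le C_\delta\eps\,\Id\le\frac12\Id$, we have $0\le L_nH_nL_n\le L_n$. Therefore
\begin{equation}\label{mono}
0\le L_{n+1}\le L_n+2C_0\eta\,b_n\Id,
\end{equation}
and $\sum b_n\le1$ closes the induction. The last assertions follow from $D^2a=(1+C_0\eta\sum_{n<\bar n}b_n)\Id-L_{\bar n}$.
\end{proof}

\begin{lemma}\label{l:saturation}
If $x\in\cD(t)$, then $h(t,x)\ge N-k+1-C\eta$.
\end{lemma}

\begin{proof}
Functions are evaluated at $x$ unless otherwise indicated. We call $n\in\{0,\dots,\bar n-1\}$ \emph{good} if $W_n\ge2\eps^2/(n+1)^2$ and
\begin{equation}\label{good}
M_{n+1}\ge\delta^{d_1(n+1-l)}M_l\qquad\text{for all }-n_1\le l\le n .
\end{equation}

\textbf{Claim 1.} \emph{The sum of $b_n$ over the good $n$ is at least $c$.}

Let $s$ be a radius as in the definition of $\cD(t)$, and let $\ell_{n+1}<s\le\ell_n$. Then $0\le n<\bar n$ and $W_n\ge(\theta\delta^d/5)^\eps\ge1/2$. So there is a first index $n_*\le\bar n$ with $S_{n_*}\ge1/2$. For $n<n_*$ we have $W_n\le C_\delta\eps$ and $S_{n+1}\le1$, hence $b_n\ge W_n/3$.

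We use a weighted form of the argument of Pliss \cite{Pl}. Put
\[
\gamma_+:=\delta^{-d\eps}-1,\qquad\gamma_-:=1-\delta^{(d_1-d)\eps},\qquad\widehat W_n:=\max_{-n_1\le l\le n}(1-\gamma_-)^{n-l}W_l\ge W_n .
\]
Condition \eqref{good} means that $W_{n+1}\ge(1-\gamma_-)\widehat W_n$. If it holds, then $\widehat W_{n+1}-\widehat W_n\le W_{n+1}-W_n\le\gamma_+W_n$. If it fails, then $\widehat W_{n+1}-\widehat W_n=-\gamma_-\widehat W_n\le-\gamma_-W_n$.

Let $\Sigma$ be the sum of $W_n$ over those $0\le n<n_*$ which satisfy \eqref{good}. Summing and using \eqref{top}, we get $-\eps^2\le\gamma_+\Sigma-\gamma_-(S_{n_*}-\Sigma)$. Thus
\[
\Sigma\ge\frac{\gamma_-/2-\eps^2}{\gamma_++\gamma_-},
\]
and the right-hand side tends to $(d_1-d)/(2d_1)$ as $\eps\to0$. The indices with $W_n<2\eps^2/(n+1)^2$ contribute at most $4\eps^2$ to $\Sigma$. This proves Claim 1.

\smallskip
\textbf{Claim 2.} \emph{Let $\lambda_k(L)$ denote the $k$-th largest eigenvalue of $L$. If $n$ is good, then}
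\[
\tr(L_nH_nL_n)\ge c\,\eta\,\delta^{(d_1-d_2)/k}\,b_n\,\lambda_k(L_n)^{2k}.
\]

Let $z\in B(x,\ell_n/4)$. By \eqref{good} with $l=n-n_1$ and by $M_n\ge M_{n+1}$,
\[
M_n(z)/M_{n-n_1}(z)\ge e^{-1}\delta^{(n_1+1)d_1}\ge e\,\delta^{n_1d_2}.
\]
Also $M_n(z)\ge e^{-1}2^{1/\eps}\theta_n\ell_n^d\ge e\,\theta_n\ell_n^d$. Hence $\sigma_n(z)=1$.

For $|y|\ge r\ell_n/2$ and $\delta$ small we have
\[
\omega_{n+1}(y)/\omega_n(y)\le\exp\big(1-\tfrac r2(\delta^{-1}-1)\big)\le\tfrac12\delta^{d_1},
\]
because $d_2<k$. By \eqref{good} with $l=n$, the ball $B(x,r\ell_n/2)$ therefore carries a mass at least $\frac12\delta^{d_1}M_n(x)\ge\frac14\delta^{d_1}M_n(z)$. This ball lies in $B(z,\ell_n/2)$.

Let $\nu$ be the image of the measure $M_n(z)^{-1}\chi((x'-z)/\ell_n)\rho(x')\,dx'$ under the map $x'\mapsto\Pi L_n(z)(x'-z)/\ell_n$. It has mass at most one, is supported in the ball of radius $2$, and satisfies $\int U_i\,d\nu=\xi_{n,\Pi,i}(z)$. It gives mass at least $\mu$ to the closed ball of radius $r$ around the image $y$ of $x$. Lemma \ref{l:convex} yields, for every $\Pi$,
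\[
\sum_i\pi_i(\xi_{n,\Pi}(z))\,\Delta U_i(y)\ge c\,\delta^{(d_1-d_2)/k}.
\]

The sum of the principal $k\times k$ minors of $L_n^2$ is at least $\lambda_k(L_n)^{2k}$, and $L_n^2\le4\,\Id$. So for some $\Pi$ the smallest eigenvalue of $\Pi L_n^2\Pi^T$ is at least $c\lambda_k(L_n)^{2k}$. For this $\Pi$,
\[
\tr\big(L_n\Pi^TD^2U_i(y)\Pi L_n\big)\ge c\,\lambda_k(L_n)^{2k}\Delta U_i(y).
\]
All the terms in $H_n$ are nonnegative matrices. Keeping only this $\Pi$ and $z\in B(x,\ell_n/4)$, we obtain Claim 2.
\smallskip

Summing the traces in \eqref{riccati} gives $\sum_n\tr(L_nH_nL_n)\le2N$. By Claims 1 and 2, some $n<\bar n$ satisfies $\lambda_k(L_n)^{2k}\le C\eta^{-1}\delta^{(d_2-d_1)/k}$. For $\delta$ small this means $\lambda_k(L_n)\le\eta$, and \eqref{mono} gives $\lambda_k(L_{\bar n})\le C\eta$. All eigenvalues of $L_{\bar n}$ are at most $1+C\eta$, so $\tr L_{\bar n}\le k-1+C\eta$. We conclude by Lemma \ref{l:matrix}.
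\end{proof}

\subsection{Time derivatives}

All the functions defined above are $C^2$ in $t$, with time derivatives continuous in $(t,x)$. This follows by induction from \eqref{virial}. The integrals defining $\Phi$ and $Y$ extend over bounded sets, so we may differentiate under them. We measure time derivatives by the rate $\Lambda_n(t,z)>0$ defined by
\[
\Lambda_n^2:=\ell_n^{-4}+\sum_{l=-n_1}^n4^{n-l}\,\frac{E_l}{\ell_l^2M_l},\qquad E_l:=\omega_l*\mathsf e .
\]
Note that $\Lambda_{n+1}\ge2\Lambda_n$, and that $\Lambda_n(z)\le e\Lambda_n(x)$ if $|z-x|\le\ell_n$. All error terms will be bounded by the two sums in the next lemma.

\begin{lemma}\label{l:sums}
One has
\[
\mathcal Q:=\sum_n\ell_n^{-2-N}\int_{\Omega_n}b_nM_n\,dz\le C_\delta\eps K,\qquad\cT:=\sum_n\ell_n^{2-N}\int_{\Omega_n}b_n\Lambda_n^2M_n\,dz\le C\cE .
\]
\end{lemma}

\begin{proof}
Let $z\in\Omega_n$ and $l:=n-n_1$. Write $\|\cdot\|_{(n)}$ for the $L^2$ norm with weight $\omega_n(\cdot-z)$. Every affine function $P$ satisfies $\|P\|_{(n)}\le\delta^{n_1N/2}\|P\|_{(l)}$. Hence
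\[
\|u\|_{(n)}\le2\|u-P\|_{(l)}+\delta^{n_1N/2}\|u\|_{(l)}\le2\|u-P\|_{(l)}+\delta^{n_1(N-d_2)/2}\|u\|_{(n)} .
\]
Since $d_2<N$, it follows that $M_n(z)\le16\|u-P\|_{(l)}^2$.

We now use the $L^2$ case of Dorronsoro's estimate \cite{Do}, whose proof is short. Let $P_z$ be the first order Taylor polynomial at $z$ of the function with Fourier transform $\one_{|\zeta|\le1/\ell_l}\hat u$. By Plancherel's theorem in the variable $z$,
\[
\int\|u-P_z\|_{(l)}^2\,dz\le C\ell_l^N\int\min\{1,|\ell_l\zeta|^4\}\,|\hat u(\zeta)|^2d\zeta .
\]
Moreover $\sum_l\ell_l^{-2}\min\{1,|\ell_l\zeta|^4\}\le C|\zeta|^2$. As $b_n\le C_\delta\eps$, the bound on $\mathcal Q$ follows.

For $\cT$, set $b_l:=1$ when $l<0$. Then $b_n\le2^{n-l}b_l$ for $l\le n$, and
\[
\cT\le\mathcal Q+\sum_{n}\sum_{l=-n_1}^n(8\delta^2)^{n-l}\int\mathsf e(x)\Big[\ell_n^{-N}\int b_l(z)\,\omega_l(x-z)\frac{M_n(z)}{M_l(z)}\,dz\Big]dx .
\]
Let $Q$ be a cube of side $\ell_l$ and center $z_Q$. We claim that $\ell_n^{-N}\int_QM_n/M_l\,dz\le C$. This is trivial if $n=l$. If $n>l$ and $z\in Q$, then $\omega_n(y-z)\le Ce^{-|y-z|/(2\ell_n)}\omega_l(y-z_Q)$ for all $y$. Thus $\ell_n^{-N}\int_QM_n\le CM_l(z_Q)\le C\inf_QM_l$, as claimed.

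By \eqref{bn}, $b_l(z)\omega_l(x-z)\le b_l(x)e^{-|x-z|/(2\ell_l)}$. Summing over a tiling by such cubes, we bound the bracket by $Cb_l(x)$. Since $\sum_{l\ge-n_1}b_l\le n_1+1$, we get $\cT\le\mathcal Q+C\cE$, which is at most $C\cE$ for $\eps$ small.
\end{proof}

Write $y_i:=M_n\xi_{n,\Pi,i}$. Let $\alpha_i^z$ denote the function $x\mapsto\alpha_{\Pi,i}((x-z)/\ell_n;L_n(t,z))$, frozen at the time under consideration.

\begin{lemma}\label{l:time}
For $\iota=1,2$ and $n\ge0$,
\begin{gather}
|\partial_t^\iota M_n|\le C\Lambda_n^\iota M_n,\qquad|\partial_t(b_n\sigma_n)|\le C\Lambda_nb_n\sqrt{\sigma_n},\qquad|\partial_t^2(b_n\sigma_n)|\le C\Lambda_n^2b_n\one_{\Omega_n},\label{t1}\\
|\partial_ty_i|\le C\Lambda_nM_n,\qquad\big|\partial_t^2y_i-\cV[\alpha_i^z]\big|\le\Lambda_n^2M_n .\label{t2}
\end{gather}
\end{lemma}

\begin{proof}
Let $-n_1\le l\le n$. By \eqref{virial} and the Cauchy--Schwarz inequality,
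\[
|\partial_tM_l|\le C\ell_l^{-1}\sqrt{M_lE_l}\le C\Lambda_nM_l,\qquad|\partial_t^2M_l|\le C\ell_l^{-2}E_l+C\ell_l^{-4}M_l\le C\Lambda_n^2M_l .
\]
For positive functions $w$, the bounds $|\partial_t^\iota w|\le C\Lambda_n^\iota w$ pass to arbitrary sums with the same constant. They pass to a product, a quotient or a power with exponent in $(0,1)$ with a controlled constant. So they hold for $W_l$, $1+S_n$, $1+S_{n+1}$ and $b_n$. Also, $\sqrt{\sigma_n}$ is a function of $\log M_n$ and $\log M_{n-n_1}$ whose first two derivatives are bounded by $C$. This proves \eqref{t1}.

In the same way, $|\int\nabla\alpha_i^z\cdot j|\le C\Lambda_nM_n$ and $|\cV[\alpha_i^z]|\le C_\delta\Lambda_n^2M_n$. The chain rule gives
\begin{equation}\label{chain}
\begin{gathered}
|\partial_ty_i|\le C\big(\Lambda_n+|\partial_tL_n|\big)M_n,\\
\big|\partial_t^2y_i-\cV[\alpha_i^z]\big|\le C_\delta\big(\Lambda_n|\partial_tL_n|+|\partial_tL_n|^2+|\partial_t^2L_n|\big)M_n .
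\end{gathered}
\end{equation}
So \eqref{t2} follows, for $\eps$ small, once we know that
\begin{equation}\label{t3}
|\partial_t^\iota L_n|\le C_\delta\eps\Lambda_n^\iota\qquad(\iota=1,2).
\end{equation}

This is trivial for $n=0$. Assume the weaker bounds $|\partial_t^\iota L_l|\le\Lambda_l^\iota$ for all $0\le l\le n$. By \eqref{chain}, $|\partial_t^\iota\xi_{l,\Pi}|\le C_\delta\Lambda_l^\iota$. The matrix $D^2a_l(x)$ is an average, over $z\in B(x,\ell_l)$, of $b_l\sigma_l$ times a function of $(\xi_{l,\Pi},L_l)$ with $C^2$ norm at most $C_\delta$. With \eqref{t1} and $b_l\le C_\delta\eps$, we obtain $|\partial_t^\iota(L_{l+1}-L_l)|\le C_\delta\eps\Lambda_l^\iota$. Since $\sum_{l\le n}\Lambda_l^\iota\le\Lambda_{n+1}^\iota$, this gives \eqref{t3} for $n+1$, with a constant independent of $n$. For $\eps$ small, the induction continues.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{l:key} when $d\ne1$.}
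$(i)$ Since $0\le\cG(\xi_{n,\Pi})\le9$, we have $|\Phi|\le C\eta Y$. The numbers $\theta_n$ decay only polynomially and $N>d$. So there is $\gamma\in(0,1)$, depending only on $N,p,\eta$, such that $\gamma\ell_n^N\int\omega\le\theta_n\ell_n^d/2$ for all $n\ge0$. On $\Omega_n$ we then have $M_n\le2\,\omega_n*(\rho\one_{\rho>\gamma})$. Therefore
\[
Y\le C\sum_n\ell_n^2\int_{\{\rho>\gamma\}}\rho\le C_\eta\,\cN(u).
\]

$(ii)$ By \eqref{t1} and the Cauchy--Schwarz inequality, $|Y'|^2\le CY\cT$ and $|Y''|\le C\cT$. We conclude by Lemma \ref{l:sums}.

$(iii)$ This is contained in Lemmas \ref{l:matrix} and \ref{l:saturation}.

$(iv)$ Fix $n,\Pi,z$, write $\xi=\xi_{n,\Pi}$, and let $\Gamma:=M_n\cG(\xi)$. A direct computation gives
\begin{align*}
\partial_t\Gamma&=\sum_i\pi_i\,\partial_ty_i+(\cG-\pi\cdot\xi)\,\partial_tM_n,\\
\partial_t^2\Gamma&=\sum_i\pi_i\,\partial_t^2y_i+(\cG-\pi\cdot\xi)\,\partial_t^2M_n+M_nD^2\cG(\partial_t\xi,\partial_t\xi).
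\end{align*}
The last term is nonpositive because $\cG$ is concave, and $|\cG-\pi\cdot\xi|\le9$. By Lemma \ref{l:time},
\[
\partial_t^2(b_n\sigma_n\Gamma)\le b_n\sigma_n\sum_i\pi_i\,\cV[\alpha_i^z]+Cb_n\Lambda_n^2M_n\one_{\Omega_n}.
\]
We multiply by $\eta\ell_n^{2-N}$, integrate and sum. As $\cV$ is linear, this yields $\Phi''\le\cV[a]+C\eta\cT$.

By Lemma \ref{l:matrix}, the first term of $\cV[a]$ is at most $4(1+C\eta)K$. The second is $-2\int h\,\mathsf p$. For the third, we use $E_n\le\ell_n^2\Lambda_n^2M_n$ and Lemma \ref{l:sums}:
\[
\Big|\int\nabla\Delta a\cdot\nabla\rho\Big|\le C_\delta\sum_n\ell_n^{-1-N}\int_{\Omega_n}b_n\sqrt{M_nE_n}\,dz\le C_\delta\sqrt{\mathcal Q\,\cT}\le C_\delta\sqrt\eps\,\cE\le\eta\,\cE .
\]
This proves Item $(iv)$.\hfill$\square$

\section{Proofs of the main theorems}\label{s:proofs}

\noindent\textbf{Proof of Theorem \ref{th:criterion}.}
We may assume that $\psi\ne0$. The function $u(t):=\overline{\psi(t_0-R^2t)}_R$ solves \eqref{NLSR} on $[0,1]$. Its energy is at most $\kappa$, and
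\[
R^2(1+\|u\|_2^2)\le\kappa,\qquad\cN(u(0))\le\kappa .
\]
Let $\eta=\eta(N,p)$ be small, to be fixed below, and let $\beta$ be given by Lemma \ref{l:key}. Since $q<p+1$, we can decrease $\beta$ so that $X\le\beta$ implies $M\le1$ and $\int M^{(p+1)/2}\le\eta X$.

For $\kappa$ small, Lemma \ref{l:X} gives $X(0)\le C\kappa<\beta$. Let $\cI=[0,T_1]$ be the largest interval of this form in $[0,1]$ on which $X\le\beta$. Choose $s_0$ by Lemma \ref{l:dilute}, then $\Phi,Y,h$ by Lemma \ref{l:key}. Set
\[
\Xi:=X+Y,\qquad\Xi_*:=\max_\cI\Xi,\qquad G(\tau):=\int_0^\tau\min\{t,\tau-t\}\,\cE(t)\,dt .
\]

\textbf{Claim 1.} \emph{$G(\tau)\le C\eta\,\Xi_*+C_{f,\eta}\kappa$ for all $\tau\in\cI$.}

By \eqref{approx} and the conservation of mass and energy,
\begin{equation}\label{energy}
\frac K2-\frac Z{p+1}\le\eta Z+C_{f,\eta}\kappa,\qquad\Big\|\mathsf p-\frac{p-1}{p+1}|u|^{p+1}\Big\|_1\le\eta Z+C_{f,\eta}\kappa .
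\end{equation}
In particular $K\le\cE\le CZ+C_{f,\eta}\kappa$ and $Z\le C\cE+C_{f,\eta}\kappa$. Items $(iii)$ and $(iv)$ of Lemma \ref{l:key}, together with Lemma \ref{l:dilute}, give
\[
\Phi''\le4K-2(N-k+1)\frac{p-1}{p+1}Z+C\eta(Z+X)+C_{f,\eta}\kappa .
\]
Since $(N-d)(p-1)=4$ and $d>k-1$,
\[
2(N-k+1)\frac{p-1}{p+1}=\frac8{p+1}+c_0,\qquad c_0:=2(d-k+1)\frac{p-1}{p+1}>0 .
\]
For $\eta$ small, \eqref{energy} now yields $\Phi''\le-c\,\cE+C\eta X+C_{f,\eta}\kappa$. We multiply by $\min\{t,\tau-t\}$ and integrate over $[0,\tau]$. The left-hand side becomes $\Phi(0)+\Phi(\tau)-2\Phi(\tau/2)$, which is at least $-C\eta\,\Xi_*$ by Lemma \ref{l:key} $(i)$. This proves Claim 1.

\smallskip
\textbf{Claim 2.} \emph{$\Xi_*\le C\,\Xi(0)+C\max_\cI G$.}

Let $\Xi(\tau)=\Xi_*$; we may assume that $\tau>0$. There is $s\in[\tau/3,2\tau/3]$ with $\tau^2\cE(s)\le9G(\tau)$. By Taylor's formula,
\[
\Xi(\tau)-\Xi(0)=\tau\,\Xi'(s)+\int_s^\tau(\tau-t)\,\Xi''dt-\int_0^st\,\Xi''dt .
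\]
Both weights are at most $2\min\{t,\tau-t\}$ on their intervals of integration. By Lemmas \ref{l:X} and \ref{l:key}, $|\Xi'|^2\le C\Xi\cE$ and $|\Xi''|\le C\cE+\Xi$. As $\tau\le1$, we obtain
\[
\Xi_*\le\Xi(0)+C\sqrt{\Xi_*G(\tau)}+CG(\tau)+\tfrac12\Xi_*,
\]
and Claim 2 follows.
\smallskip

The constants $C$ in the two claims do not depend on $\eta$, and $\Xi(0)\le C_\eta\kappa$. We fix $\eta$ so small that the term $C\eta\,\Xi_*$ can be absorbed. This gives
\[
\Xi_*+\max_\cI G\le C_f\kappa .
\]
For $\kappa$ small we get $X\le\beta/2$ on $\cI$, and so $T_1=1$. Then $G(1)\le C_f\kappa$ provides a time $s\in[1/3,2/3]$ with $K(s)+Z(s)\le C_f\kappa$. By Lemma \ref{l:local}, $R^{2-d}\|\nabla\psi(t_0)\|_2^2=K(0)\le1$.\hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{th:apriori}.}
Let $v:=\psi(t)\ne0$ and
\[
R_0:=\min\Big\{t^{1/2},\Big(\frac\kappa{1+m+I^+}\Big)^{\frac1{2-d}}\Big\},\qquad R_1:=\|\nabla v\|_2^{-\frac2{2-d}} .
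\]
Then $\|\nabla v\|_2^2=R_0^{d-2}(R_0/R_1)^{2-d}$. So we may assume that $R_1<R_0$, and we only have to bound $\log(R_0/R_1)$. By Theorem \ref{th:criterion},
\begin{equation}\label{everyscale}
\cN(v_R)>\kappa\qquad\text{for every }R\in(R_1,R_0].
\end{equation}
Since $2<p_c<q$, Fubini's theorem and the substitution $s=R^{2/(p-1)}|v(x)|$ give
\begin{equation}\label{layer}
\int_0^\infty\cN(v_R)\frac{dR}R=\frac{p-1}2\Big(\int_0^\infty\min\{s^2,s^q\}\frac{ds}{s^{p_c+1}}\Big)\int|v|^{p_c}dx=C\|v\|_{p_c}^{p_c}.
\end{equation}
Hence $\kappa\log(R_0/R_1)\le C\|v\|_{p_c}^{p_c}$.

For the Sobolev norm, let $s_q:=N/2-N/q\in(s_c,N/2)$. Write $v_R=w_1+w_2$, where $w_1$ contains the frequencies $|\zeta|>1$ and $w_2$ the others. Then $\cN(v_R)\le C(\|w_1\|_2^2+\|w_2\|_q^q)$ and $\|w_2\|_q\le C\|w_2\|_{\dot H^{s_q}}$. Thus \eqref{everyscale} implies
\[
c_f\le\int\min\{1,|\zeta|^{2s_q}\}\,|\widehat{v_R}|^2d\zeta=R^{-2s_c}\int\min\{1,|R\zeta|^{2s_q}\}\,|\hat v|^2d\zeta .
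\]
Integrating against $dR/R$, we get $c_f\log(R_0/R_1)\le C\|v\|_{\dot H^{s_c}}^2$. This proves \eqref{apriori}.

For the pure power, we apply \eqref{apriori} to the solution $\psi(R^2\,\cdot)_R$ at the time $t/R^2$. This replaces $1+m$ by $R^{d-2}+R^{-2}m$, and we let $R\to\infty$.\hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem \ref{th:blowup}.}
By \eqref{approx} and the conservation laws, $\|\psi\|_{p+1}^{p+1}\le C_\psi(1+\|\nabla\psi\|_2^2)$.

$(i)$ We first recall why $\liminf_{t\to T}(T-t)^{1-s_c}\|\nabla\psi(t)\|_2^2>0$. Otherwise there is a time $t_0$ close to $T$ such that, with $R^2=T-t_0$, the solution $\psi(t_0+R^2t)_R$ satisfies the assumptions of Lemma \ref{l:local} with $s=0$ on every interval $[0,\tau]$, $\tau<1$. Then $\|\nabla\psi\|_2$ stays bounded up to $T$, which is impossible. It now suffices to take logarithms in \eqref{apriori}.

$(ii)$ As $t\to T$, we have $R_1\to0$, while $R_0$ stays away from zero. The functional $\cN$ is continuous on $L^2$. So \eqref{everyscale} gives $\cN(\psi^*_R)\ge\kappa$ for all small $R$, and $\|\psi^*\|_{p_c}=\infty$ by \eqref{layer}.

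$(iii)$ Let $\psi_{>\lambda}$ be the part of $\psi$ with frequencies $|\zeta|>\lambda$, where $\lambda$ is large, and let $t_\lambda:=T-\lambda^{-2}$. For $t\le t_\lambda$ the assumption gives $\|\psi_{>\lambda}(t)\|_2\le C_\psi\lambda^{-s_c}$. For $t>t_\lambda$, Duhamel's formula and the Strichartz inequality give
\[
\big\|\psi(t)-e^{i(t-t_\lambda)\Delta}\psi(t_\lambda)\big\|_2\le C_\psi\lambda^{-2}+C_\psi\Big\|(T-\cdot)^{-\frac{(1-s_c)p}{p+1}}\Big\|_{L^{\bar q'}(t_\lambda,T)}\le C_\psi\lambda^{-s_c},
\]
because $1-1/\bar q-(1-s_c)p/(p+1)=s_c/2$. Thus $\|\psi_{>\lambda}(t)\|_2\le C_\psi\lambda^{-s_c}$ for all $t$.

Let $c_n$, $n\in\mathbb Z$, be $2^{ns_c}$ times the $L^2$ norm of the part of $\psi(t)$ with $2^n<|\zeta|\le2^{n+1}$. Using also the mass and the gradient, we have
\[
c_n\le C_\psi\min\big\{2^{ns_c},\ 1,\ (2^n\sqrt{T-t})^{s_c-1}\big\}.
\]
Hence $\sum c_n^2$ and $\sum c_n^{p_c}$ are $O(|\log(T-t)|)$. The first sum controls $\|\psi(t)\|^2_{\dot H^{s_c}}$. The second controls $\|\psi(t)\|_{p_c}^{p_c}$, by the embedding $\dot B^{s_c}_{2,p_c}\hookrightarrow L^{p_c}$, which follows from the Sobolev inequalities by real interpolation \cite{BL}.\hfill$\square$

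\section{Final remarks}\label{s:final}

\begin{remark}
Let $f(z)=|z|^{p-1}z$, $\psi_0\ne0$ and $I\le0$. Applied backward in time, Theorem \ref{th:apriori} bounds the lifespan by
\[
T^{1-s_c}\le C\,\|\nabla\psi_0\|_2^{-2}\exp\big(C\|\psi_0\|_{p_c}^{p_c}\big).
\]
Neither the mass nor the variance appears. For $H^1$ data, this is a quantitative and nonradial form of the Liouville theorem on which \cite{MR} is based.
\end{remark}

\begin{remark}
By Theorem \ref{th:apriori}, a global solution is bounded in $H^1$ if and only if it is bounded in $L^{p_c}$. We do not know whether every global solution is bounded. By \eqref{everyscale}, a counterexample would have to be nontrivial at every scale between $R_1$ and $R_0$ each time its gradient is large, and then escape from collapse.
\end{remark}

\begin{remark}
Condition $(A2)$ singles out one critical exponent. The class of \cite{JL} also contains nonlinearities such as $F(s)=|s|^{2+4/N}\log(1+|s|^\alpha)$, which are mass supercritical only by a logarithm. For them the gain $c_0$ of Section \ref{s:proofs} disappears. It is an open problem to decide whether an Orlicz norm plays the role of $L^{p_c}$ in that case.
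\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{ACP} G. Alberti, M. Cs\"ornyei, D. Preiss, Structure of null sets in the plane and applications, European Congress of Mathematics, Eur. Math. Soc., 2005, 3--22.
\bibitem{BC} H. Berestycki, T. Cazenave, Instabilit\'e des \'etats stationnaires dans les \'equations de Schr\"odinger et de Klein--Gordon non lin\'eaires, C. R. Acad. Sci. Paris 293 (1981), 489--492.
\bibitem{BL} J. Bergh, J. L\"ofstr\"om, Interpolation Spaces, Springer, 1976.
\bibitem{CF} M. Cardoso, L. G. Farah, Blow-up solutions of the intercritical inhomogeneous NLS equation: the non-radial case, arXiv:2105.10748.
\bibitem{Ca} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, Amer. Math. Soc., 2003.
\bibitem{CW} T. Cazenave, F. B. Weissler, The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$, Nonlinear Anal. 14 (1990), 807--836.
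\bibitem{Do} J. R. Dorronsoro, A characterization of potential spaces, Proc. Amer. Math. Soc. 95 (1985), 21--31.
\bibitem{ESS} L. Escauriaza, G. Seregin, V. \v Sver\'ak, $L_{3,\infty}$-solutions of Navier--Stokes equations and backward uniqueness, Russian Math. Surveys 58 (2003), 211--250.
\bibitem{EG} L. C. Evans, R. F. Gariepy, Measure Theory and Fine Properties of Functions, CRC Press, 1992.
\bibitem{Gl} R. T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, J. Math. Phys. 18 (1977), 1794--1797.
\bibitem{He} L. I. Hedberg, On certain convolution inequalities, Proc. Amer. Math. Soc. 36 (1972), 505--510.
\bibitem{HR} J. Holmer, S. Roudenko, Divergence of infinite-variance nonradial solutions to the 3D NLS equation, Comm. Partial Differential Equations 35 (2010), 878--905.
\bibitem{JL} L. Jeanjean, S.-S. Lu, A mass supercritical problem revisited, Calc. Var. Partial Differential Equations 59 (2020), Paper No. 174.
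\bibitem{Ki} J. Kinnunen, The Hardy--Littlewood maximal function of a Sobolev function, Israel J. Math. 100 (1997), 117--124.
\bibitem{MR} F. Merle, P. Rapha\"el, Blow up of the critical norm for some radial $L^2$ super critical nonlinear Schr\"odinger equations, Amer. J. Math. 130 (2008), 945--978.
\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations, Geom. Funct. Anal. 20 (2010), 1028--1071.
\bibitem{OT} T. Ogawa, Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation, J. Differential Equations 92 (1991), 317--330.
\bibitem{Pl} V. A. Pliss, On a conjecture of Smale, Differ. Uravn. 8 (1972), 268--282.
\bibitem{Se} G. Seregin, A certain necessary condition of potential blow up for Navier--Stokes equations, Comm. Math. Phys. 312 (2012), 833--845.
\bibitem{Ya} B. Yang, Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation, arXiv:2611.40675.
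\bibitem{X} Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$, preprint, arXiv:2612.14554.
\end{thebibliography}

\end{document}
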